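\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Thm}[Lemma]{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Localization of water waves]{Anderson localization of water waves over random topography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study linear gravity waves in a two-dimensional channel with a random bottom, in full potential theory. The bottom is a sum of translates of a smooth bump, with independent amplitudes that have a density and need not be small. We prove that the Dirichlet--Neumann operator almost surely has pure point spectrum, filling $[0,\infty)$, with exponentially decaying eigenfunctions. Waves of all frequencies are therefore localized, as predicted by Devillard, Dunlop \& Souillard. In the long wave regime we show that every eigenfunction decays at the rate $\sigma^2k^2/8$ to leading order, where $k$ is the wavenumber and $\sigma^2$ is the variance of the white noise that represents the bottom on large scales. The proof of localization uses no transfer matrices. It also gives localization at all energies for the continuum Anderson model in a strip.
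\end{abstract}
\maketitle

\section{Introduction}

A surface wave in a channel is partly reflected by each irregularity of the bottom. When the irregularities are random and extend indefinitely, these reflections are expected to stop propagation altogether. This is the Anderson localization of water waves. In the shallow water approximation it concerns a Sturm--Liouville operator, to which the one-dimensional theory applies. For the actual linearized equations it concerns the Dirichlet--Neumann operator, which is nonlocal and couples the propagating wave to infinitely many evanescent ones. To our knowledge, localization has not been proved for this operator in any range of frequencies. Here we prove it at all frequencies, and we compute the localization length of long waves.

Our treatment of long waves draws on the work of de Bouard, Craig, D\'{\i}az-Espinosa, Guyenne \& Sulem (2008) \cite{BCDGS} on KdV waves over a random bottom. They split the wave into right and left moving components, which the bottom couples. They observe that on long scales the bottom enters through its primitive, a Brownian motion with a single variance parameter. Its product with the wave that it has itself scattered then leaves a deterministic term. We work at a fixed frequency and over unbounded distances, with two arguments. First, on rare stretches of the bottom the coupling of the two components is resonant, and these stretches act as barriers. An average over the frequency shows that what lies between two barriers, however long, cannot undo their effect. Second, for long waves over typical stretches, the deterministic term is the inverse localization length. To isolate it we show that the phase of the decaying wave is almost independent of the bottom behind it.

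There are three results. Theorem~\ref{ThmA} states that the spectrum is almost surely pure point, with exponentially decaying eigenfunctions. Theorem~\ref{ThmB} states that an eigenfunction of small wavenumber $k$ decays at the exact rate $\sigma^2k^2/8+\Oh(k^{13/6})$. The constant $\sigma>0$ is the variance parameter of the conformal coordinate along the surface. Neither theorem assumes small or slowly varying topography. Theorem~\ref{ThmC} gives localization at all energies for random Schr\"odinger operators in a continuum strip.

Localization of water waves was predicted by Guazzelli, Guyon \& Souillard (1983) \cite{GGS} in shallow water. Devillard, Dunlop \& Souillard (1988) \cite{DDS} extended the prediction to potential theory by means of approximate transfer matrices, and Belzons, Guazzelli \& Parodi (1988) \cite{BGP} observed the effect. Recent experiments on scattering by disorder are reported in \cite{CCFF}. The localization length is studied by asymptotic and numerical methods in Nachbin (1995) \cite{N95}. The conformal coordinate was used for rough bottoms by Hamilton (1977) \cite{H77}, and the effective depth of a random bottom is due to Rosales \& Papanicolaou (1983) \cite{RP}. Gloria \& Lee (2026) \cite{GL} give a consistency analysis of the combined homogenization and shallow water limit. Spectral gaps over periodic bottoms are established in Craig, Gazeau, Lacave \& Sulem (2018) \cite{CGLS}.

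The rigorous results on localization at all energies that we know of in such geometries involve finitely many channels. They include Klein, Lacroix \& Speis (1990) \cite{KLS} for discrete strips and Damanik, Sims \& Stolz (2002) \cite{DSS} for the continuum line. The survey of Boumaza (2023) \cite{Bou} describes the matrix-valued models that have been studied in place of the continuum strip. For acoustic operators and waveguides, localization is known near spectral edges with Lifshitz tails; see Figotin \& Klein (1996) \cite{FK} and Kleespies \& Stollmann (2000) \cite{KS}. Several of our tools come from this literature. Barriers were used by Simon \& Spencer (1989) \cite{SS}, and spectral gaps serve as barriers in Stolz (1997) \cite{St}. Weak-type bounds for localized resolvents are central to Aizenman et al.\ (2006) \cite{AENSS}. The passage from almost every energy to the spectrum is that of Kotani (1986) \cite{Ko} and Simon \& Wolff (1986) \cite{SW}. The expansion of a Lyapunov exponent in polar variables follows Pastur \& Figotin (1992) \cite{PF}.

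The plan is the following. Section~2 describes the equations, the ensemble and the Dirichlet--Neumann operator. Section~3 introduces the random coordinate and proves the scale separation lemma. Localization is proved in Section~4, and the long wave regime is treated in Section~5. Section~6 contains the extension to strips and some remarks on the hypotheses.

\section{Formulation}

\subsection{The linearized equations}

The fluid at rest occupies $\Omega=\{(x,y):-h+\beta(x)<y<0\}$. For $f\in H^{1/2}(\R)$, let $Ef\in H^1(\Omega)$ be the harmonic function with trace $f$ on the surface and zero normal derivative on the bottom. The Dirichlet--Neumann operator $Gf=\partial_yEf(\cdot,0)$ is the nonnegative self-adjoint operator on $L^2(\R)$ with quadratic form $\int_\Omega|\nabla Ef|^2$. The linearized Hamilton equations give $\partial_t^2\eta+gG\eta=0$ for the surface elevation. A wave of frequency $\sqrt{g\lambda}$ thus has a potential satisfying
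\begin{equation}\label{wave}
\Delta\varphi=0\ \text{ in }\Omega,\qquad \partial_y\varphi=\lambda\varphi\ \text{ on }y=0,\qquad \partial_n\varphi=0\ \text{ on the bottom}.
\end{equation}

The bottom is
\[
\beta(x)=\sum_{j\in\Z}\omega_jB(x-j),
\]
under the following hypotheses.
\begin{itemize}
\item[(H1)] $B$ is smooth, nonnegative, not identically zero, and supported in $[-r,r]$ for some integer $r$. Moreover $\sup_x\sum_jB(x-j)<h$.
\item[(H2)] The $\omega_j\in[-1,1]$ are independent with a common law. This law has a density, and its support contains a neighborhood of $0$.
\end{itemize}
For every $\omega\in[-1,1]^\Z$ the depth lies between two constants $0<h_-<h_+$, and each derivative of $\beta$ is uniformly bounded. The constants $c,C$ below may depend on $h$, $B$, the law of $\omega_0$ and a bounded range of $\lambda$. They do not depend on $\omega$ or on position.

\subsection{Description of $G$ and of its resolvent}

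The substitution $y=(h-\beta(x))\zeta$ identifies $H^1(\Omega)$ with $V=H^1(\R\times(-1,0))$, with uniformly equivalent norms. Let $Q_j$ be the part of the fluid over $(j,j+1)$, and write $\|\varphi\|_j=\|\varphi\|_{H^1(Q_j)}$. For complex $z$, define $P(z):V\to V^*$ by the symmetric bilinear form
\[
\langle P(z)\varphi,\psi\rangle=\int_\Omega\nabla\varphi\cdot\nabla\psi-z\int_\R\varphi(x,0)\psi(x,0)\,dx .
\]
In the variables $(x,\zeta)$ its coefficients are uniformly elliptic and depend smoothly on $\beta$ and $\beta'$. A \emph{solution on an interval $J$} is a locally $H^1$ function annihilated by this form against test functions supported over $J$. This is the weak form of \eqref{wave}, with $\lambda=z$.

The space $V$ is the sum of $EH^{1/2}$ and of the subspace $V_0$ of functions vanishing on the surface. The two are orthogonal for the form. Hence $P(z)$ is invertible exactly when $z$ is outside the spectrum of $G$, and
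\begin{equation}\label{res}
P(z)^{-1}=P_0^{-1}+E(G-z)^{-1}E^t .
\end{equation}
Here $P_0^{-1}$ solves the problem in $V_0$; it is bounded and independent of $z$. Let
\[
R_{ij}(z):H^1(Q_i)^*\to H^1(Q_j)
\]
be $P(z)^{-1}$ with source in $Q_i$, restricted to $Q_j$. By symmetry $\|R_{ij}\|=\|R_{ji}\|$. If $\varphi$ is a solution on $J$ and $\chi(x)$ is a cutoff supported in $J$, then
\begin{equation}\label{cut}
\langle P(z)(\chi\varphi),\psi\rangle=\int_\Omega\nabla\chi\cdot(\varphi\nabla\psi-\psi\nabla\varphi).
\end{equation}
So $\chi\varphi$ has sources only in the cells $Q_i$ where $\chi$ varies, of norm at most $C\|\varphi\|_i$.

Hadamard's formula for a variation $b$ of the bottom reads
\begin{equation}\label{had}
\frac{d}{ds}\Big|_{s=0}(G(\beta+sb)f,f)=-\int_\R b(x)\,|\nabla Ef|^2(x,-h+\beta(x))\,dx .
\end{equation}
At the flat bottom, with $D=-i\partial_x$, it gives the expansion used in \cite{BCDGS},
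\begin{equation}\label{exp}
G(\eps b)=D\tanh(hD)-\eps\,D\sech(hD)\,b\,D\sech(hD)+\Oh(\eps^2).
\end{equation}
For $b$ smooth with bounded derivatives, the remainder is $\Oh(\eps^2)$ as an operator from $H^{1/2}$ to $H^{-1/2}$, by the smooth dependence of the coefficients.

\begin{Lemma}\label{HS}
Let $\Pi$ be the spectral projection of $G$ on a bounded interval $I$.

{\rm(i)} The map $T_jf=E\Pi f|_{Q_j}$ is Hilbert--Schmidt from $L^2(\R)$ to $H^1(Q_j)$, with $\|T_j\|_{HS}\le C$.

{\rm(ii)} For spectrally almost every $\lambda\in I$ there is a nonzero solution on $\R$ with $\|\varphi\|_j=\Oh(1+|j|)$.
\end{Lemma}

\begin{proof}
For $\|f\|=1$, each $\varphi_n=EG^n\Pi f$ is bounded in $H^1(\Omega)$, and $\partial_y\varphi_n=\varphi_{n+1}$ on the surface. Two applications of elliptic regularity for the Neumann problem bound $\varphi_0$ in $H^3$, hence in $C^1$. An operator into $L^2(Q_j)$ that is bounded into $L^\infty(Q_j)$ is Hilbert--Schmidt. This proves (i).

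By (i), $T=E\Pi$ is Hilbert--Schmidt into the space with squared norm $\sum_j(1+j^2)^{-1}\|\varphi\|_j^2$. The measure $A\mapsto T1_A(G)T^*$ therefore has a density $M(\lambda)\ge0$, of trace one, with respect to its own trace $m$. As $E$ is injective, $m$ has the same null sets in $I$ as the spectral measure of $G$. For a test function $\psi$ we have
\[
\int_\Omega\nabla E\Pi f\cdot\nabla\psi=\int_\R(G\Pi f)\,\psi(\cdot,0).
\]
Replace $f$ by $1_A(G)T^*v$ and differentiate with respect to $m$, for countable dense sets of $v$ and $\psi$. It follows that for $m$-almost every $\lambda$ the range of $M(\lambda)$ consists of solutions.
\end{proof}

\section{Random coordinates and scale separation}

\subsection{The conformal coordinate}

Let $X+i\Psi$ map $\Omega$ conformally onto $\R\times(0,1)$, preserving the two ends. Then $\Psi$ is the bounded harmonic function equal to $0$ on the bottom and to $1$ on the surface. We write $X(x)=X(x,0)$ and
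\[
\rho(x)=X'(x)=\partial_y\Psi(x,0).
\]

\begin{Lemma}\label{conf}
We have $1/h_+\le\rho\le1/h_-$ and $|X(x,y)-X(x)|\le C$. The value $\rho(x)$ is strictly increasing in each $\omega_j$. If two bottoms agree on $(x-\ell,x+\ell)$, their values of $\rho(x)$ differ by at most $Ce^{-c\ell}$.
\end{Lemma}

\begin{proof}
The maximum principle gives $1+y/h_-\le\Psi\le1+y/h_+$, and hence the bounds on $\rho$. Schauder estimates give $|\nabla X|=|\nabla\Psi|\le C$. Raising the bottom lowers $\Psi$, so it strictly increases $\rho$ by Hopf's lemma.

For the last claim take $x=0$ and $c=\pi/(4h_+)$. Over $(-\ell,\ell)$, the difference of the two functions $\Psi$ vanishes on the surface and on the bottom, and it is at most $1$ in modulus. It is therefore dominated by $\sqrt2\cosh(cx)\cos(cy)/\cosh(c\ell)$. The gradient estimate at the surface finishes the proof.
\end{proof}

\subsection{Scale separation}

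Define the effective depth $h_*$ and the fluctuation $\nu$ by
\[
\frac1{h_*}=\Ex\int_0^1\rho\,dx,\qquad \nu=h_*\rho-1 .
\]
With $\nu_j=\int_j^{j+1}\nu\,dx$, the variance parameter is
\begin{equation}\label{sigma}
\sigma^2=\sum_{j\in\Z}\Ex(\nu_0\nu_j).
\end{equation}
The next lemma is the form that we need of the scale separation principle of \cite[Section 3]{BCDGS}. For an integer $L\ge1$ put
\[
S=\int_0^L\nu\,dx,\qquad S_1=\int_0^L(L-x)\nu\,dx .
\]

\begin{Lemma}\label{sep}
The series \eqref{sigma} converges, and $\sigma>0$. Moreover
\[
\Ex S=0,\qquad \Ex S^2=\sigma^2L+\Oh(1),\qquad \Ex S_1=\Oh(L).
\]
Let $Z$, with $|Z|\le1$, be a function of $(\omega_j)_{j>L+\ell}$ and of variables independent of $\omega$. Then for $Y\in\{S,S_1,S^2\}$,
\[
|\Ex(YZ)-\Ex Y\,\Ex Z|\le CL^2e^{-c\ell}.
\]
\end{Lemma}

\begin{proof}
By Lemma~\ref{conf}, setting to zero all amplitudes at distance more than $\ell$ from $x$ changes $\nu(x)$ by at most $Ce^{-c\ell}$. Independence then gives $|\Ex(\nu_0\nu_j)|\le Ce^{-c|j|}$, the formula for $\Ex S^2$, and the last assertion. Since $\Ex\nu_j=0$, we have $\Ex S=0$, and each unit interval contributes $\Oh(1)$ to $\Ex S_1$. The $\nu_j$ are increasing functions of independent variables, so they are nonnegatively correlated by Harris' inequality. Hence $\sigma^2\ge\Ex\nu_0^2>0$.
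\end{proof}

\section{Localization at all frequencies}

\subsection{Attenuation between two cells}

Let $\operatorname{Im}z>0$ and $i<j$. Define $N(i,j;z)$ as the least constant such that
\[
\|\varphi\|_j\le N(i,j;z)\,\|\varphi\|_i
\]
for all solutions on $(i,\infty)$ with finite $H^1$ norm there. By \eqref{cut}, $N(i,j;z)\le C\|R_{ij}(z)\|$. For real $\lambda$ set
\[
N^*(i,j)=\limsup_{\eps\downarrow0}N(i,j;\lambda+\mathrm{i}\eps),\qquad R^*_{ij}=\limsup_{\eps\downarrow0}\|R_{ij}(\lambda+\mathrm{i}\eps)\| .
\]
Whenever these quantities are finite, and for $i<j<n$,
\begin{equation}\label{sub}
N^*(i,j)\le CR^*_{ij},\qquad N^*(i,n)\le N^*(i,j)\,N^*(j,n).
\end{equation}
The solutions that define $N$ are the restrictions of $P(z)^{-1}F$ with $F$ supported in $\{x\le i\}$. Since $P(z)^{-1}$ is strongly continuous in $(z,\omega)$, the function $N$ is lower semicontinuous. Thus $N^*$, and likewise $R^*$, is Borel in $(\lambda,\omega)$.

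We need three lemmas, which are proved in Section~\ref{proofs}. The bound in the first is independent of the distance between the cells, and this is essential.

\begin{Lemma}\label{weak}
For every bounded interval $I$ and all $\omega,i,j$, we have $\int_I(R^*_{ij})^{1/2}\,d\lambda\le C$.
\end{Lemma}

\begin{Lemma}\label{bragg}
For every $\lambda_0>0$ outside a countable set, there are $\alpha,\delta,C>0$ with the following property. For each integer $n\ge2$ there is an event $\mathcal B_n$ of positive probability, depending on finitely many $\omega_j$, on which every solution on $(0,2n+1)$ with $|z-\lambda_0|\le\delta$ satisfies
\[
\|\varphi\|_n\le Ce^{-\alpha n}\big(\|\varphi\|_0+\|\varphi\|_{2n}\big).
\]
\end{Lemma}

\begin{Lemma}\label{avg}
Let $\mathcal N$ be a Borel set of pairs $(\lambda,\omega)$ whose sections $\mathcal N(\omega)$ almost surely have Lebesgue measure zero. Let $\omega'$ be obtained from $\omega$ by replacing $\omega_0$ with an independent copy. Then, almost surely, the spectral projection of $G(\omega)$ on $\mathcal N(\omega')$ vanishes.
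\end{Lemma}

\subsection{Decay at a fixed frequency and pure point spectrum}

A solution on a half-line is \emph{subexponential} if $\limsup|j|^{-1}\log\|\varphi\|_j\le0$ along that half-line. It \emph{decays exponentially} if this upper limit is negative.

\begin{Prop}\label{fixed}
There is a Borel set of pairs $(\lambda,\omega)$, of full measure in $(0,\infty)\times[-1,1]^\Z$, on which every subexponential solution on a half-line decays exponentially.
\end{Prop}

\begin{proof}
The hypotheses are invariant under reflection, so we consider right half-lines only. By Lemma~\ref{weak}, for almost every $\lambda$ all the $R^*_{ij}$ are almost surely finite, and $\Ex\log^+N^*(0,1)<\infty$.

\emph{Step 1: the barriers.} Take $\lambda_0$ as in Lemma~\ref{bragg}, and let $I=(\lambda_0-\delta/2,\lambda_0+\delta/2)$. Fix $n$. Distant translates of $\mathcal B_n$ are independent. So we can choose $L$ such that, with probability at least $1/2$, the translate of $\mathcal B_n$ by some integer $p\in[1,L-2n-1]$ occurs. Call this event $\mathcal A$, and let $p$ be the first such integer. Neither $\mathcal A$ nor $p$ depends on $\lambda$.

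On $\mathcal A$, estimate a solution successively at the two ends of the barrier, at its middle, and at $L$. For almost every $\lambda\in I$ this gives
\[
N^*(0,L)\le Ce^{-\alpha n}\big(N^*(0,p)+N^*(0,p+2n)\big)\,N^*(p+n,L).
\]
Off $\mathcal A$ we use $N^*(0,L)\le CR^*_{0L}$. By \eqref{sub} and Lemma~\ref{weak}, in both cases
\[
\log N^*(0,L)\le-\alpha n\,1_{\mathcal A}+U(\lambda,\omega),\qquad U\ge0,\qquad\int_IU\,d\lambda\le C,
\]
with $C$ independent of $n$, $L$ and $\omega$. Consequently $\Ex\log N^*(0,L)<0$ for all $\lambda\in I$ outside a set of measure $2C/(\alpha n)$.

Now $n$ is arbitrary, and countably many intervals $I$ cover $(0,\infty)$ up to a countable set. So for almost every $\lambda$ there is some $L$ with $\Ex\log N^*(0,L)<0$. Kingman's subadditive ergodic theorem then gives, almost surely,
\begin{equation}\label{king}
\limsup_{j\to\infty}j^{-1}\log N^*(i,j)<0\qquad\text{for every }i .
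\end{equation}

\emph{Step 2: real frequencies.} Fix $(\lambda,\omega)$ such that \eqref{king} holds and all $R^*_{ij}$ are finite. Let $\varphi$ be a subexponential solution on $(i,\infty)$. Let $\chi$ rise from $0$ to $1$ within $(i,i+1)$, so that $F=P(\lambda)(\chi\varphi)$ is supported in $Q_i$.

Take $j\ge i+2$ and $F'\in H^1(Q_j)^*$. As $\eps\downarrow0$, the functions $P(\lambda+\mathrm{i}\eps)^{-1}F'$ are bounded in every cell. A subsequence converges locally weakly to some $\psi$ with $P(\lambda)\psi=F'$. By \eqref{king}, $\psi$ decays exponentially at $+\infty$. Green's formula for $\chi\varphi$ and $\psi$ therefore has no term at infinity, and it gives $F'(\varphi)=F(\psi)$. Since $\|\psi\|_i\le R^*_{ji}\|F'\|$ and $F'$ is arbitrary,
\[
\|\varphi\|_j\le CR^*_{ij}\|\varphi\|_i\le CR^*_{i,i+1}\,N^*(i+1,j)\,\|\varphi\|_i .
\]
The right side decays exponentially in $j$.
\end{proof}

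\begin{Thm}\label{ThmA}
Assume {\rm(H1)} and {\rm(H2)}. Almost surely, the spectrum of $G$ is $[0,\infty)$ and is pure point. For every eigenfunction $f$ there are $C_f,c_f>0$ such that
\[
|Ef(x,y)|\le C_fe^{-c_f|x|}\qquad\text{in }\Omega .
\]
\end{Thm}

\begin{proof}
Let $\mathcal N$ consist of the pairs excluded in Proposition~\ref{fixed}, together with those where $\lambda=0$. By Lemma~\ref{avg}, almost surely $G(\omega)$ has no spectral mass on $\mathcal N(\omega')$. The two bottoms agree for $|x|>r$. Hence for $\lambda\notin\mathcal N(\omega')$, every polynomially bounded solution on $\R$ for the bottom $\omega$ decays exponentially at both ends. If it is nonzero, its trace is an eigenfunction.

By Lemma~\ref{HS}(ii), the spectral measure is therefore carried by eigenvalues. No eigenvalue lies in $\mathcal N(\omega')$, so every eigenfunction decays exponentially. Elliptic regularity gives the pointwise bound.

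Finally, for all $n$ there are almost surely stretches of length $n$ on which $|\omega_j|\le1/n$. Let $\lambda=k\tanh(hk)$ with $k>0$. Cutting off the flat-bottom wave $e^{ikx}\cosh(kh(\zeta+1))$ to such a stretch gives $\|P(\lambda)\varphi\|_{V^*}\le Cn^{-1}\|\varphi\|_V$. So every $\lambda>0$ is in the spectrum.
\end{proof}

\subsection{Proofs of the three lemmas}\label{proofs}

\begin{proof}[Proof of Lemma~\ref{weak}]
Let $\Pi$ be the spectral projection on the $1$-neighborhood of $I$. For $\operatorname{Re}z\in I$, the operator $(G-z)^{-1}(1-\Pi)$ is uniformly bounded from $H^{-1/2}$ to $H^{1/2}$. By \eqref{res} it remains to estimate
\[
K(z)=T_j(G-z)^{-1}T_i^*,
\]
with $T_i,T_j$ as in Lemma~\ref{HS}.

We use the weak type $(1,1)$ inequality for the maximal Cauchy integral \cite[Chapter III]{Ga}: for a finite complex measure $m$,
\[
\Big|\Big\{\lambda:\ \sup_{\eps>0}\Big|\int\frac{dm(s)}{s-\lambda-\mathrm{i}\eps}\Big|>a\Big\}\Big|\le\frac{C\|m\|}{a}.
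\]
Applied to spectral measures, it gives for $v,v'\in L^2$
\begin{equation}\label{kol}
\int_I\sup_{\eps>0}\big|((G-\lambda-\mathrm{i}\eps)^{-1}v,v')\big|^{1/2}d\lambda\le C\big(\|v\|\,\|v'\|\big)^{1/2}.
\end{equation}

Let $\xi,\xi'$ be independent standard complex Gaussian vectors over $H^1(Q_i)$ and $H^1(Q_j)$, and denote their expectation by $\Ex'$. Since $T_i$ and $T_j$ are Hilbert--Schmidt, $v=T_i^*\xi$ and $v'=T_j^*\xi'$ lie in $L^2$, with $\Ex'\|v\|^2,\Ex'\|v'\|^2\le C$. For any unit vector $e$, averaging first in $\xi'$ and then in $\xi$,
\[
\Ex'|(K\xi,\xi')|^{1/2}=c\,\Ex'\|K\xi\|^{1/2}\ge c\,\Ex'|(K\xi,e)|^{1/2}=c^2\|K^*e\|^{1/2}.
\]
Thus $\|K(z)\|^{1/2}\le C\,\Ex'|((G-z)^{-1}v,v')|^{1/2}$. Taking the expectation of \eqref{kol} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{bragg}]
Write $\lambda_0=k\tanh(hk)$ with $k>0$, and $\hat B(q)=\int Be^{-iqx}dx$. We assume that $k\notin\frac\pi2\Z$ and $\hat B(2k)\ne0$. This excludes a countable set, because $\hat B$ is entire and $\hat B(0)>0$.

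\emph{Step 1: a gap at $\lambda_0$.} Consider the configuration $\omega_j^*=\eps\cos(2kj)$. Its bottom is $\eps b$, where
\[
b(x)=\operatorname{Re}\sum_{l\in\Z}\hat B(2k+2\pi l)\,e^{i(2k+2\pi l)x}.
\]
The frequencies of $b$ with $l\ne0$ stay at a positive distance from $\{0,\pm2k\}$. Let $\Pi$ be the Fourier projection on the two intervals $(\pm k-q_0,\pm k+q_0)$, which carry the right and left moving waves. If $q_0$ is small, only the terms with $l=0$ contribute to $\Pi b\Pi$.

By \eqref{exp}, up to $\Oh(\eps^2)$, the operator $\Pi(G(\eps b)-\lambda_0)\Pi$ acts on the pair $(\hat f(k+q),\hat f(-k+q))$, $|q|<q_0$, as the matrix
\begin{equation}\label{matrix}
\begin{pmatrix}d(q)&\eps a(q)\\ \eps\overline{a(q)}&d(-q)\end{pmatrix}.
\end{equation}
Here
\[
d(q)=(k+q)\tanh(h(k+q))-\lambda_0,\qquad a(q)=\frac{\hat B(2k)\,(k^2-q^2)}{2\cosh(h(k+q))\cosh(h(k-q))}.
\]
We have $d(q)d(-q)\le-cq^2$ and $|a(q)|\ge c$. So the determinant has modulus at least $c(q^2+\eps^2)$, while the entries are $\Oh(|q|+\eps)$. The inverse of \eqref{matrix} is therefore $\Oh(1/\eps)$.

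On the range of $1-\Pi$, the compression of $G(\eps b)-\lambda_0$ has a bounded inverse from $H^{-1/2}$ to $H^{1/2}$ for small $\eps$. The two off-diagonal blocks are $\Oh(\eps)$. The Schur complement thus differs from \eqref{matrix} by $\Oh(\eps^2)$, and it is invertible. We fix $\eps$ so small that $\lambda_0$ is outside the spectrum of $G(\eps b)$ and that $[-2\eps,2\eps]$ lies in the support of $\omega_0$.

\emph{Step 2: decay across the gap.} There is $\delta\in(0,\eps)$ such that $P(z)^{-1}$ is uniformly bounded when $|z-\lambda_0|\le\delta$ and $\sup_j|\omega_j-\omega_j^*|\le\delta$. Conjugation by $e^{w(x)}$, with $w$ bounded and $|w'|\le\alpha$, changes $P(z)$ by $\Oh(\alpha)$. For small $\alpha$ it follows that
\[
\|R_{ij}(z)\|\le Ce^{-\alpha|i-j|}
\]
for all these $z$ and $\omega$.

Let $\mathcal B_n$ be the event that $|\omega_j-\omega_j^*|\le\delta$ for $-r\le j\le2n+1+r$. It has positive probability. Replacing the other amplitudes by $\omega_j^*$ does not change the bottom over $(0,2n+1)$. Apply the last bound for this modified bottom to $\chi\varphi$, where $\chi$ is supported in $(0,2n+1)$ and equals $1$ on $(1,2n)$. By \eqref{cut} we obtain the lemma.
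\end{proof}

\begin{proof}[Proof of Lemma~\ref{avg}]
We condition on $\omega'$. This fixes the null set $A=\mathcal N(\omega')$ and all the amplitudes except $s=\omega_0$, which has a density. Write $G_s$ for the operator. It suffices to show that $1_A(G_s)=0$ for Lebesgue almost every $s\in[-1,1]$.

By \eqref{had}, $\frac d{ds}G_s=-K_s^*K_s$, where $K_sf$ is $B^{1/2}\nabla Ef$ evaluated on the bottom. We claim that $K_s$ is Hilbert--Schmidt on $L^2$, uniformly in $s$. Given $F\in L^2(\Omega)$, solve $-\Delta w=F$ with $w=0$ on the surface and $\partial_nw=0$ on the bottom. Then $\int_\Omega F\,Ef=-\int f\,\partial_yw(\cdot,0)$, and $H^2$ regularity for $w$ gives $\|Ef\|_{L^2(\Omega)}\le C\|f\|_{L^2}$. Regularity near the bottom now gives $\sup|K_sf|\le C\|f\|_{L^2}$. As $B$ has compact support, the claim follows.

Thus $G_s=G_0-\int_0^sK_u^*K_u\,du$, where the integral converges in the trace class. We now follow the argument of Birman and Solomyak, as presented in \cite{Si}. Duhamel's formula gives
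\[
\tr\big(e^{i\tau G_1}-e^{i\tau G_{-1}}\big)=-i\tau\int_{-1}^1\tr\big(K_se^{i\tau G_s}K_s^*\big)\,ds .
\]
By Krein's trace formula for trace class perturbations \cite[Chapter 8]{Ya}, the left side equals $i\tau\int e^{i\tau\lambda}\xi(\lambda)\,d\lambda$ for some $\xi\in L^1(\R)$. Comparing Fourier transforms, the finite measure
\[
A'\longmapsto\int_{-1}^1\tr\big(K_s1_{A'}(G_s)K_s^*\big)\,ds
\]
is absolutely continuous. Hence $K_s1_A(G_s)=0$ for almost every $s$.

For such $s$, let $f$ be in the range of $1_{A\cap[0,n]}(G_s)$. Then $f\in H^{1/2}$, and $\nabla Ef$ vanishes on an arc of the bottom. By uniqueness in the Cauchy problem for Laplace's equation, $Ef$ is constant. Since $f\in L^2$, it is zero. As $n$ is arbitrary, $1_A(G_s)=0$.
\end{proof}

\section{The long wave regime}

Throughout this section solutions are real, $\lambda>0$ is small, and the wavenumber $k$ is defined by
\[
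k^2=\lambda/h_* .
\]
All constants are independent of $k$.

\subsection{Change of variables}

Set $\mu=1/h_+$. We call a solution on $\R$ \emph{slow} if $\|\varphi\|_j=\Oh(e^{\mu|j|})$. For a slow solution, let $u(x)$ be the mean of $\varphi$ with respect to $d\Psi$ along the curve $\{X=X(x)\}$. Define also
\[
v(x)=\int_{-h+\beta(x)}^0\partial_x\varphi\,dy,\qquad w=\frac{v}{kh_*},\qquad u+iw=Ae^{-i\theta},\quad A\ge0 .
\]
Thus $v$ is the flux, and $u\pm w$ are the two counterpropagating components. We refer to $A$ as the amplitude and to $\theta$ as the phase.

\begin{Lemma}\label{slow}
For small $k$ and every $\omega$, the slow solutions form a two-dimensional space, which is parametrized by $(u,w)(x)$ at any one point $x$. For a nonzero slow solution,
\begin{equation}\label{pru}
(\log A)'=-\tfrac12k\nu\sin2\theta+\Oh(k^3),\qquad\theta'=k+k\nu\sin^2\theta+\Oh(k^3),
\end{equation}
and
\begin{equation}\label{loc}
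\|\varphi-u(j)\|_j\le CkA(j),\qquad ckA(j)\le\|\varphi\|_j\le CA(j).
\end{equation}
\end{Lemma}

\begin{proof}
Let $f=\varphi(\cdot,0)$. In the conformal variables, $\varphi$ is harmonic in $\R\times(0,1)$, with $\partial_\Psi\varphi=0$ at $\Psi=0$ and $\partial_\Psi\varphi=F:=\lambda f/\rho$ at $\Psi=1$. Expand
\[
\varphi=u+\sum_{n\ge1}\varphi_n(X)\cos(n\pi(1-\Psi)).
\]
Then $u_{XX}=-F$ and $-\partial_X^2\varphi_n+n^2\pi^2\varphi_n=2F$. Moreover $u_X=v$, since the flux is the same through any two curves joining $(x,0)$ to the bottom. By Lemma~\ref{conf}, a slow solution grows at most like $e^{|X|}$. This excludes the homogeneous solutions $e^{\pm n\pi X}$, so
\begin{equation}\label{modes}
\varphi_n(X)=\frac1{n\pi}\int e^{-n\pi|X-X'|}F(X')\,dX'.
\end{equation}
Summing over $n$ and returning to the variable $x$, we obtain the exact system
\begin{equation}\label{sys}
u'=k(1+\nu)w,\qquad w'=-kf,\qquad f=u+\lambda\mathcal Kf,
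\end{equation}
where
\[
\mathcal Kf(x)=-\frac1\pi\int\log\big(1-e^{-\pi|X(x)-X(x')|}\big)f(x')\,dx' .
\]
Conversely, a solution of \eqref{sys} of growth $\Oh(e^{\mu|x|})$ defines a slow solution through \eqref{modes}.

Fix $x_0$, and use the norm $\sup_xe^{-\mu|x-x_0|}|\cdot|$. Both $\mathcal K$ and integration from $x_0$ are bounded in this norm, uniformly in $x_0$ and $\omega$. Substitute $f=(1-\lambda\mathcal K)^{-1}u$ in \eqref{sys}. The integrated system is then a contraction for small $k$. Hence each value of $(u,w)(x_0)$ determines exactly one slow solution, and
\[
|f(x)|+A(x)\le CA(x_0)e^{\mu|x-x_0|}.
\]
This holds for every $x_0$, so $|f-u|\le Ck^2A$. Therefore $w'=-ku+\Oh(k^3A)$, and \eqref{pru} follows.

Near $X(j)$, formula \eqref{modes} gives $|\partial_X\varphi_n|+n|\varphi_n|\le Ck^2A(j)/n$, while $|v|\le CkA(j)$. Conformal invariance of the Dirichlet integral yields $\|\nabla\varphi\|_{L^2(Q_j)}\le CkA(j)$. Also $|f-u(j)|\le CkA(j)$ on $(j,j+1)$. The Poincar\'e inequality gives the first estimate of \eqref{loc}, and with it the upper bound in the second.

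For the lower bound, the first estimate gives $\|\varphi\|_j\ge c|u(j)|-CkA(j)$. This suffices if $|u(j)|\ge C'kA(j)$ with $C'$ large. Otherwise $|w|\ge A(j)/2$ on $(j,j+1)$, and the flux gives $\|\varphi\|_j\ge ckA(j)$.
\end{proof}

For two solutions with the same $\lambda$ on an interval, the Wronskian
\[
W(\varphi,\tilde\varphi)=\int_{-h+\beta(x)}^0(\varphi\,\partial_x\tilde\varphi-\tilde\varphi\,\partial_x\varphi)\,dy
\]
is independent of $x$, by Green's formula.

\begin{Lemma}\label{wr}
Let $\varphi$ and $\tilde\varphi$ be nonzero slow solutions for two bottoms that agree on $(j_0,\infty)$. Then for every integer $j\ge j_0$,
\begin{equation}\label{W}
W(\varphi,\tilde\varphi)=kh_*A(j)\tilde A(j)\big(\sin(\theta(j)-\tilde\theta(j))+\Oh(k)\big).
\end{equation}
If both solutions tend to zero at $+\infty$, then for all $j\ge j_0$
\[
|\sin(\theta(j)-\tilde\theta(j))|\le Ck,
\]
and the ratio $A(j)/\tilde A(j)$ stays between two positive constants.
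\end{Lemma}

\begin{proof}
Average $W$ over $(j,j+1)$. By \eqref{loc}, and since $v'=\Oh(k^2A)$, we get $W=(u\tilde v-\tilde uv)(j)+\Oh(k^2A\tilde A)$. This is \eqref{W}. If both solutions tend to zero, then $W=0$, which gives the bound on the phases.

Consider $W(\varphi,\cdot)$ and $W(\tilde\varphi,\cdot)$ as linear forms on the two-dimensional space of slow solutions for the second bottom. Both vanish on $\tilde\varphi$, and the second is nonzero by \eqref{W}. Hence $W(\varphi,\cdot)=a\,W(\tilde\varphi,\cdot)$ for some constant $a$. Evaluate both sides on the slow solution with amplitude $1$ and phase $\tilde\theta(j)+\pi/2$ at $j$. Formula \eqref{W} gives $A(j)=|a|\tilde A(j)(1+\Oh(k))$, and in particular $a\neq0$.
\end{proof}

\subsection{The localization length}

The matrices $M_j:(u,w)(0)\mapsto(u,w)(j)$ form a cocycle over the shift, with bounded generator and bounded inverse. For a single bottom, $W$ is an alternating form on a two-dimensional space. It is thus a multiple of the determinant in the coordinates $(u,w)(j)$, and by \eqref{W} the factor is $kh_*(1+\Oh(k))$. Since $W$ does not depend on $j$, we have $\det M_j=1+\Oh(k)$ uniformly in $j$. The Lyapunov exponents are therefore $\pm\gamma(\lambda)$, for a deterministic $\gamma(\lambda)\ge0$.

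\begin{Prop}\label{lyap}
For almost every small $\lambda$, we have $\gamma(\lambda)>0$ and
\begin{equation}\label{law}
\gamma(\lambda)=\tfrac18\sigma^2k^2+\Oh(k^{13/6}).
\end{equation}
\end{Prop}

\begin{proof}
If $\gamma(\lambda)=0$, then almost surely $j^{-1}\log\|\varphi\|_j\to0$ for all nonzero slow solutions, by \eqref{loc}. Proposition~\ref{fixed} rules this out for almost every $\lambda$. We fix $\lambda$ with $\gamma>0$. By Oseledets' theorem, there is almost surely a unique line of slow solutions that decay at $+\infty$. Let $A$ and $\theta$ refer to this line. Then $\theta$ modulo $\pi$ is stationary under integer shifts, and for every integer $L\ge1$
\begin{equation}\label{mean}
-\gamma L=\Ex\log\big(A(L)/A(0)\big).
\end{equation}
We choose $L=\lfloor k^{-2/5}\rfloor$ and $\ell=\lceil\log^2(1/k)\rceil$. The length $L$ is large compared with the scale of the bottom and small compared with the wavelength. Write $\theta_L=\theta(L)$.

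\emph{Step 1: the phase is almost independent of the bottom behind it.} Resample independently all $\omega_j$ with $j\le L+\ell$. Let $\hat\theta$ be the phase, at $n=L+\ell+r$, of the decaying solution for the new bottom. The two bottoms agree on $(n,\infty)$. Lemma~\ref{wr} and \eqref{pru} give $\theta_L=\hat\theta+\Oh(k\ell)$ modulo $\pi$.

Lemma~\ref{sep} applies to bounded functions of $\hat\theta$. For a fixed smooth $\pi$-periodic function $\Phi$ and $Y\in\{S,S_1,S^2\}$, we conclude that
\begin{equation}\label{fact}
\Ex\big(Y\Phi(\theta_L)\big)=\Ex Y\;\Ex\Phi(\theta_L)+\Oh(k\ell\,\Ex|Y|)+\Oh(k^{10}).
\end{equation}

\emph{Step 2: the phase is almost uniform.} On $[0,L]$ we have $|\theta-\theta_L|\le CkL$. So \eqref{pru} gives
\begin{equation}\label{phase}
\theta(x)=\theta_L-k(L-x)-k\sin^2\theta_L\int_x^L\nu+\Oh(k^2L^2).
\end{equation}
For $m=1,2$ it follows that
\[
e^{2im\theta_L}-e^{2im\theta(0)}=2imk\,e^{2im\theta_L}\big(L+S\sin^2\theta_L\big)+\Oh(k^2L^2).
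\]
The left side has mean zero by stationarity, and $\Ex|S|\le CL^{1/2}$. Hence
\begin{equation}\label{unif}
|\Ex e^{2im\theta_L}|\le C(L^{-1/2}+kL)\le Ck^{1/5}.
\end{equation}

\emph{Step 3: the product of the noise with the scattered wave.} Insert \eqref{phase} into $\sin2\theta$. As in \cite[Section 3]{BCDGS}, the iterated integral of the noise is a function of its primitive:
\[
\int_0^L\nu(x)\int_x^L\nu(x')\,dx'\,dx=\tfrac12S^2 .
\]
We obtain
\[
\int_0^L\nu\sin2\theta\,dx=S\sin2\theta_L-2kS_1\cos2\theta_L-kS^2\cos2\theta_L\sin^2\theta_L+\Oh(k^2L^3).
\]
We take expectations, using \eqref{fact}, \eqref{unif} and Lemma~\ref{sep}. The first term gives $\Oh(k\ell L^{1/2})$. The second gives $\Oh(k^{6/5}L+k^2\ell L^2)$. For the third we use the identity
\[
\cos2\theta\sin^2\theta=-\tfrac14+\tfrac12\cos2\theta-\tfrac14\cos4\theta,
\]
and it gives $kL\big(\tfrac14\sigma^2+\Oh(k^{1/5})\big)$. Since $L^{-1/2}$ and $kL^2$ are both $\Oh(k^{1/5})$,
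\[
\Ex\int_0^L\nu\sin2\theta\,dx=kL\big(\tfrac14\sigma^2+\Oh(\ell k^{1/5})\big).
\]
By \eqref{pru} and \eqref{mean}, $\gamma L$ equals $k/2$ times this quantity, up to $\Oh(k^3L)$. This proves \eqref{law}.
\end{proof}

\begin{Thm}\label{ThmB}
Assume {\rm(H1)} and {\rm(H2)}. There are deterministic constants $\lambda_1,C>0$ such that, almost surely, every eigenfunction $f$ of $G$ with eigenvalue $\lambda<\lambda_1$ satisfies
\[
\lim_{|j|\to\infty}\frac{\log\|Ef\|_j}{|j|}=-\gamma(\lambda),\qquad\Big|\gamma(\lambda)-\frac{\sigma^2\lambda}{8h_*}\Big|\le C\lambda^{13/12},
\]
where $\sigma>0$ is given by \eqref{sigma}.
\end{Thm}

\begin{proof}
Let $\mathcal N$ be the set of pairs $(\lambda,\omega)$, with $0\le\lambda<\lambda_1$, at which one of the following fails: the conclusion of Proposition~\ref{lyap}; the existence of a slow solution with $j^{-1}\log A(j)\to-\gamma(\lambda)$ as $j\to+\infty$; the corresponding statement at $-\infty$. This is a Borel set. It is null by Proposition~\ref{lyap} and Oseledets' theorem. By Lemma~\ref{avg}, almost surely no eigenvalue of $G(\omega)$ lies in $\mathcal N(\omega')$.

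We may take $f$ real. Then $Ef$ is a slow solution for $\omega$, and it tends to zero at both ends. The bottoms $\omega$ and $\omega'$ agree on $(r,\infty)$. By Lemma~\ref{wr}, the amplitude of $Ef$ there is comparable to that of the decaying slow solution for $\omega'$. With \eqref{loc} this gives the limit at $+\infty$. The limit at $-\infty$ follows by reflection.
\end{proof}

\section{Remarks on strips and on the hypotheses}

Section~4 uses the water wave structure only through Lemmas~\ref{HS}, \ref{bragg} and \ref{avg}. We check these for a Schr\"odinger operator, for which the number of propagating channels grows without bound with the energy.

Let $\Sigma\subset\R^{d-1}$, $d\ge2$, be a bounded connected open set with smooth boundary. On $\R\times\Sigma$, with Dirichlet conditions, consider
\[
H=-\Delta+\sum_{j\in\Z}\sum_{a=1}^p\omega_{j,a}U_a(x-j,y).
\]
The $U_a$ are real, bounded and compactly supported in $x$. We assume that $U_1\ge0$, and that $U_1\ge c>0$ on some open set. The $\omega_{j,a}$ are independent, with a common law as in (H2).

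\begin{Thm}\label{ThmC}
Almost surely, $H$ has pure point spectrum and all its eigenfunctions decay exponentially in $|x|$.
\end{Thm}

\begin{proof}
Take $V=H_0^1(\R\times\Sigma)$, $P(z)=H-z$, $Q_j=(j,j+1)\times\Sigma$, and $E$ the identity. Formula \eqref{cut} is unchanged. Iterated local $W^{2,q}$ estimates bound $\Pi f$ in $C^1$ by $C\|f\|_{L^2}$. This gives Lemma~\ref{HS}, and hence Lemma~\ref{weak}.

For Lemma~\ref{avg} we vary $s=\omega_{0,1}$. The spectral averaging bound for a nonnegative linear perturbation \cite{CH} states that
\[
\int\|1_A(H_s)U_1^{1/2}v\|^2\,ds\le C|A|\,\|v\|^2 .
\]
If $A$ is null, then $U_1^{1/2}1_A(H_s)=0$ for almost every $s$. In the notation of Lemma~\ref{HS}, the solutions in the range of $M(\lambda)$ then vanish on an open set, for $m$-almost every $\lambda\in A$. They vanish identically by unique continuation. Since $\tr M(\lambda)=1$, we get $m(A)=0$.

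For Lemma~\ref{bragg} only Step 1 changes. Let $e_1<e_2<\dots$ be the distinct Dirichlet eigenvalues of $\Sigma$, with eigenspaces $Y_n$. If $\lambda_0<e_1$, take $\omega^*=0$. If $e_N<\lambda_0<e_{N+1}$, put $k_n=\sqrt{\lambda_0-e_n}$ for $n\le N$, and take
\[
\omega^*_{j,1}=\eps\sum_{n\le N}\cos(2k_nj),\qquad\omega^*_{j,a}=0\quad(a\ge2).
\]
Let $C_n$ be the compression to $Y_n$ of multiplication by $\int U_1(x,y)e^{-2ik_nx}dx$. Its determinant is an entire function of $k_n$. It is nonzero at $k_n=0$, because an element of $Y_n$ cannot vanish on an open set unless it is zero. The functions $1,k_1,\dots,k_N$ of $\lambda_0$ are analytic, and they are linearly independent since the $k_n$ have distinct branch points. So, outside a countable set of $\lambda_0$, all the $C_n$ are invertible, and the relation
\[
\pm k_l\pm k_m\in2k_n+2\pi\Z
\]
holds only in the trivial case $k_n+k_n=2k_n$.

Let $\Pi$ be the sum over $n\le N$ of the projections on $Y_n$ with frequencies in $x$ within $q_0$ of $\pm k_n$. For small $q_0$, the compression $\Pi(H-\lambda_0)\Pi$ is the direct sum over $n$ and $|q|<q_0$ of the blocks
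\[
\begin{pmatrix}q^2+2k_nq&\frac\eps2C_n\\ \frac\eps2C_n^*&q^2-2k_nq\end{pmatrix}.
\]
The singular value decomposition of $C_n$ reduces each block to matrices of the form \eqref{matrix}. The Schur complement argument then shows that $\lambda_0$ is outside the spectrum for small $\eps$.

The proof of Proposition~\ref{fixed}, now for all real $\lambda$, and the first two paragraphs of the proof of Theorem~\ref{ThmA} apply as written.
\end{proof}

An example is a planar strip tiled by unit squares, with an independent constant value of the potential on each square. A common shift of these values only shifts the energy. So in this example any compactly supported law with a density is allowed, provided that its support has an interior point.

The density in (H2) is used only in Lemma~\ref{avg}. Propositions~\ref{fixed} and \ref{lyap} hold without it. We do not prove pure point spectrum for singular laws, such as Bernoulli amplitudes. The barrier argument also gives no useful value for the decay rate at a general frequency, since the barriers are very rare. It is only for long waves, where scale separation applies, that we obtain the rate.

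\end{document}
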